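\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbM}{\mathbb{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
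\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\Gss}{G^{\mathrm{ss}}}
\newcommand{\Grs}{G^{\mathrm{rs}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Local integrability of relative characters]{On local integrability of relative characters for $p$-adic symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $p$-adic symmetric spaces on which all relative characters are locally integrable. We attach to a symmetric pair a number $\alpha(G,H)$, read off from $\mathfrak{sl}_2$-triples, and prove that the relative characters of finite length representations are all locally-$L^{\alpha}$ if and only if $\alpha<\alpha(G,H)$. Local integrability holds over every finite extension exactly for the nice pairs of Sekiguchi, and it implies the density of regular semisimple orbital integrals. The proof adapts Tsai's scaling argument for ordinary characters.
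\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$, with a uniformizer $\varpi$ of absolute value $q^{-1}$. Let $\theta$ be an involution of a connected reductive $F$-group $\bbG$, and let $\bbH$ be an open $F$-subgroup of $\bbG^{\theta}$. We write $G$, $H$ for the groups of $F$-points and $\fg=\fh\oplus\fp$ for the decomposition under $\theta$. Haar measures are used throughout to identify distributions with generalized functions.

Let $\pi$ be a finitely generated admissible complex representation of $G$, and let $\chi_1,\chi_2$ be smooth unitary characters of $H$. For $\ell_1\in\Hom_H(\pi,\chi_1)$ and $\ell_2\in\Hom_H(\tilde{\pi},\chi_2)$, the distribution
\[
\Theta(f)=\langle\ell_1,\pi(f)\ell_2\rangle,\qquad f\in C_c^{\infty}(G),
\]
is called a \emph{relative} (or \emph{spherical}) \emph{character}. Ordinary characters arise from $G=H\times H$, and they are locally integrable by a theorem of Harish-Chandra \cite{HC99}. Rader and Rallis \cite{RR96} discovered that this theorem can fail for other symmetric spaces, and so can the density of regular orbital integrals. It has remained a problem to say when it holds; see the introduction of \cite{CCL26} for a recent statement, and Remark \ref{rmk:earlier} for the known cases. We give a necessary and sufficient condition.

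Put $s(g)=g\theta(g)^{-1}$, and let $\Gss$ be the set of $g\in G$ for which $s(g)$ is semisimple. For $g\in\Gss$ let $\fg_s$ be the centralizer of $s=s(g)$, and put
\[
M=H\cap gHg^{-1},\qquad \fp_s=\fp\cap\fg_s,\qquad V=\fp\cap[\fg_s,\fg_s],\qquad d=\dim V.
\]
The group $M$ has Lie algebra $\fm=\fh\cap\fg_s$ and acts on $\fp_s$ and $V$. The regular semisimple set $\Grs\subset\Gss$ is defined by $d=0$. Let $\cN\subset V$ be the set of nilpotent elements. Each $e\in\cN$ belongs to an $\mathfrak{sl}_2$-triple $(e,h_e,e^-)$ with $h_e\in\fm$ and $e^-\in V$, the zero triple if $e=0$. Writing $V^e$ for the centralizer of $e$ in $V$, we define
\[
\nu(e)=2\dim[\fm,e]-\tr(\ad h_e\,|\,V^e),\qquad
\alpha(G,H)=\min\Big(\frac{2d}{\nu(e)}-1\Big).
\]
The minimum runs over all $g\in\Gss$ and $e\in\cN$ with $\nu(e)>0$, and it is $\infty$ if there are none.

\begin{theorem}\label{thm:main}
For a real number $\alpha\ge1$ the following are equivalent.
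\begin{enumerate}[label=(\Roman*)]
\item\label{I} $\alpha<\alpha(G,H)$.
\item\label{II} Every relative character is represented by a locally-$L^{\alpha}$ function on $G$.
\item\label{III} Every relative character with $\chi_1=\chi_2=1$ is represented by a locally-$L^{\alpha}$ function on $G$.
\end{enumerate}
In particular, all relative characters are locally integrable functions if and only if $\nu(e)<d$ for all $g\in\Gss$ and all non-zero $e\in\cN$.
\end{theorem}

\begin{corollary}\label{cor:density}
Suppose $\alpha(G,H)>1$. If $f\in C_c^{\infty}(G)$ has integral zero over $HgH$ for every $g\in\Grs$, then every $H\times H$-invariant distribution on $G$ vanishes on $f$.
\end{corollary}

The number $\alpha(G,H)$ depends on the rational form of the pair, but there is also a criterion over $\bar F$. Let $\fa$ be a Cartan subspace of $\fp\otimes\bar F$, and let $m_{\beta}$ be the multiplicity in $\fg\otimes\bar F$ of a weight $\beta$ of $\fa$. The pair is called \emph{nice} if it satisfies Sekiguchi's condition \cite{Sek85} that $m_{\beta}+m_{2\beta}\le2$ for all $\beta\ne0$.

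\begin{theorem}\label{thm:nice}
The pair is nice if and only if $\alpha(\bbG(E),\bbH(E))>1$ for every finite extension $E/F$.
\end{theorem}

Local integrability and density therefore hold for all $F$-forms of
\[
\GL_n/\rO_n,\quad \Sp_{2n}/\GL_n,\quad \GL_{2n}/(\GL_n\times\GL_n),\quad \SO_{2n+k}/(\SO_{n+k}\times\SO_n)
\]
with $0\le k\le2$, for example for $\rU_{2n}/(\rU_n\times\rU_n)$. They also hold for all forms of $E_6/C_4$, $E_6/A_5A_1$, $E_7/A_7$, $E_8/D_8$, $F_4/C_3A_1$ and $G_2/A_1A_1$.

The idea behind \ref{I}$\Rightarrow$\ref{II} is due to Tsai \cite{Tsa26}, who used it for ordinary characters. Local expansions and induction reduce the question to the nilpotent cone. There a single inequality between scaling exponents makes a geometric series converge and also rules out a singular part. We run this argument on transversal slices, and then show that the inequality is necessary. The main argument is in \S\ref{sec:proof}; its inputs from representation theory are proved in \S\ref{sec:ing}.

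\section{The proof}\label{sec:proof}

Choose a faithful representation of $\bbG$ that is isomorphic to its twist by $\theta$. Let $B$ be its trace form, and let $\varrho(X)$ be the largest absolute value of an eigenvalue of $X\in\fg$. Fix an additive character $\psi$ of $F$ with conductor $\cO_F$. Fourier transforms on $V$ and $\fp_s$ are taken with respect to $\psi\circ B$, and $\hat T(\varphi)=T(\hat\varphi)$.

For $g\in\Gss$ and a unitary character $\chi$ of $M$, let $J_{\chi}$ be the space of distributions supported on $\cN$ that transform under $M$ by $\chi$. For $T\in J_{\chi}$, the transform $\hat T$ on $\fp_s$ is the pull-back of $\hat T$ on $V$ under the orthogonal projection. For a function or generalized function $\xi$ put $(R\xi)(X)=\xi(\varpi^2X)$, and for a distribution $T$ put $(R^*T)(\varphi)=T(R\varphi)$. On $V$ we have
\begin{equation}\label{eq:R}
R^*T=q^{2d}R^{-1}T,\qquad R\hat T=\widehat{R^*T}.
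\end{equation}
Steps 1 and 2 concern a fixed $g\in\Gss$ with $d>0$.

\begin{enumerate}[label=Step \arabic*.,ref=Step \arabic*,leftmargin=*]
\item\label{st:slice} Let $e\in\cN$, and let $\lambda_e$ be the cocharacter of $M$ with derivative $h_e$. Put
\[
S=e+V^{e^-},\qquad c_t(X)=t^2\Ad(\lambda_e(t))^{-1}X,\qquad c=c_{\varpi}.
\]
We have $V=[\fm,e]\oplus V^{e^-}$, and $V^{e^-}$ is dual to $V^e$. The map $c_t$ fixes $e$ and has eigenvalues $t^{j+2}$ on $V^{e^-}$, where $j\ge0$ runs over the eigenvalues of $\ad h_e$ on $V^e$. Hence $c$ contracts $S$ to $e$ and multiplies volumes on $S$ by $q^{-(2d-\nu(e))}$. Choose a compact open neighborhood $\Omega$ of $e$ in $S$ with $c\Omega\subset\Omega$, and put $\Sigma=\Omega\setminus c\Omega$. Then $\Omega\setminus\{e\}$ is the disjoint union of the shells $c^n\Sigma$, $n\ge0$.

The action map $M\times S\to V$ is submersive at $(1,e)$, and by contraction it is submersive everywhere. So a $\chi$-equivariant generalized function $\xi$ on $V$ has a restriction $\xi|_S$. Near a point of $S$, it is zero (resp.\ an $L^{\alpha}$ function) if and only if $\xi|_S$ is. Moreover
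\begin{equation}\label{eq:slice}
(R\xi)|_S=u\cdot(\xi|_S)\circ c,\qquad u=\chi(\lambda_e(\varpi)),\quad |u|=1.
\end{equation}

Nilpotent orbits are stable under multiplication by squares. The orbit of a nilpotent $X\in S\setminus\{e\}$ thus contains the non-constant curve $c_t(X)$ in $S$. Since the orbit is transversal to $S$, its dimension is larger than that of the orbit of $e$.

\item\label{st:eigen} Let $T\in J_{\chi}$ be non-zero, and let $e$ lie in an orbit of maximal dimension in $\supp T$. By \ref{st:slice}, $T|_S$ is a non-zero multiple of $\delta_e$. There are finitely many nilpotent orbits, so $J_{\chi}$ is finite-dimensional. We also have
\begin{equation}\label{eq:delta}
\delta_e\circ c=q^{2d-\nu(e)}\delta_e.
\end{equation}
By \eqref{eq:R}, \eqref{eq:slice} and \eqref{eq:delta}, if $T$ is an eigenvector of $R^*$ then its eigenvalue has absolute value $q^{\nu(e)}$. In particular, the eigenvalues of $R$ on $\widehat{J_{\chi}}$ have absolute value at most $q^{\nu_{\max}}$, where $\nu_{\max}=\max_{\cN}\nu\ge0$.
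\end{enumerate}

\smallskip
We now assume \ref{I} and prove \ref{II}. Let $\Theta$ be a relative character.

\begin{enumerate}[resume,label=Step \arabic*.,ref=Step \arabic*,leftmargin=*]
\item The set of points near which $\Theta$ is an $L^{\alpha}$ function is open and stable under $H\times H$. By fact \ref{fact:ss} of \S\ref{sec:ing}, we need only show that it contains each $g\in\Gss$. We use induction on $\dim\fg_s$. By Proposition \ref{prop:LCE}, there are $\chi$ and $T\in J_{\chi}$ with
\[
\Theta(\exp(X)g)=\hat T(X)\qquad\text{for $X$ near $0$ in $\fp_s$.}
\]
If $d=0$ then $\hat T$ is constant and we are done. Suppose $d>0$. Then \ref{I} gives
\begin{equation}\label{eq:key}
\alpha\nu_{\max}<2d-\nu(e)\qquad\text{for all }e\in\cN.
\end{equation}

Let $X\in V\setminus\cN$ be small. By \ref{fact:slice}, the semisimple part of $s(\exp(X)g)$ has a centralizer smaller than $\fg_s$. By \ref{fact:ss} and the induction hypothesis, $\hat T$ is therefore locally-$L^{\alpha}$ on $\Lambda_0\setminus\cN$ for some lattice $\Lambda_0\subset V$. The same holds for every element of the span $W$ of $\{R^n\hat T:n\ge0\}$. This space is finite-dimensional, so $R^nW=W$ for all $n$. Hence all its elements are locally-$L^{\alpha}$ on $V\setminus\cN$.

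\item\label{st:series} We show that all $\xi\in W$ are $L^{\alpha}$ functions near each $e\in\cN$, by descending induction on the dimension of the orbit of $e$. The case $e=0$ will complete the proof of \ref{II}. By \ref{st:slice}, the restriction of $\xi$ to $S\setminus\{e\}$ is a locally-$L^{\alpha}$ function, which we call $\xi^{\circ}$. The norm of $\xi^{\circ}$ in $L^{\alpha}(\Sigma)$ is a seminorm on $W$. So \eqref{eq:slice} and \ref{st:eigen} give
\[
\int_{c^n\Sigma}|\xi^{\circ}|^{\alpha}
=q^{-n(2d-\nu(e))}\int_{\Sigma}|(R^n\xi)^{\circ}|^{\alpha}
=O\big(n^{\alpha\dim W}q^{-n(2d-\nu(e)-\alpha\nu_{\max})}\big).
\]
The sum over $n$ converges by \eqref{eq:key}, and $\xi^{\circ}\in L^{\alpha}(\Omega)$.

\item\label{st:sing} We can now write $\xi|_S=\xi^{\circ}+a(\xi)\delta_e$ for a linear form $a$ on $W$. By \eqref{eq:slice} and \eqref{eq:delta},
\[
a(R\xi)=u\,q^{2d-\nu(e)}a(\xi).
\]
By \eqref{eq:key} we have $2d-\nu(e)>\nu_{\max}$, so $uq^{2d-\nu(e)}$ is not an eigenvalue of $R$ on $W$. Thus $a=0$, which proves \ref{II}.
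\end{enumerate}

\smallskip
Clearly \ref{II} implies \ref{III}. We next assume \ref{III} and prove \ref{I}. Given $g\in\Gss$ and a non-zero $e\in\cN$, we have to show that $(1+\alpha)\nu(e)<2d$.

\begin{enumerate}[resume,label=Step \arabic*.,ref=Step \arabic*,leftmargin=*]
\item Proposition \ref{prop:real} provides a lattice $\Lambda\subset\fp_s$, a number $t>0$ and a relative character with $\chi_1=\chi_2=1$, whose local expansion $T\in J_1$ at $g$ satisfies, for $n\gg0$,
\[
T(R^n1_{\Lambda})=q^{2n\dim\fp_s}\vol\{Y\in\Lambda:\varrho(Y)\le tq^{-2n}\}.
\]
After conjugating $e$ we may assume $e\in\Lambda$. Apply the construction of \ref{st:slice} to $\fp_s$ in place of $V$. If $\Omega$ and an open subgroup $M_0\subset M$ are small enough, the set on the right contains $\Ad(M_0)c^n\Omega$ for all $n$. By submersivity its volume is at least a constant times $q^{-n(2\dim\fp_s-\nu(e))}$. Hence $T(R^n1_{\Lambda})\ge Cq^{n\nu(e)}$ with $C>0$.

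It follows that the span of the $(R^*)^nT$, $n\ge0$, contains an eigenvector $T'$ whose eigenvalue $\mu$ satisfies $|\mu|\ge q^{\nu(e)}$. By \ref{st:eigen} there is $e'\in\supp T'$ with $|\mu|=q^{\nu(e')}$, and then $\nu(e')\ge\nu(e)$. By \ref{III}, $\hat T$ is an $L^{\alpha}$ function near $0$, and hence so is $\xi=\widehat{T'}$. As $R\xi=\mu\xi$, it is locally-$L^{\alpha}$ on all of $V$.

\item\label{st:gauss} We claim that $e'\in\supp\xi$. Put $Q(X)=\frac12B(X,X)$ and let $\varphi\in C_c^{\infty}(V)$ be invariant under a lattice $L$. For large $b\in F$, the integral of $\psi(bQ)$ over each non-zero coset of $L$ vanishes, while its integral $\gamma_b$ over $L$ does not \cite{Wei64}. Completing the square shows that the Fourier transform of $\varphi\cdot\psi(bQ)$ is
\[
Y\mapsto\gamma_b\,\psi(-Q(Y)/b)\,\varphi(-Y/b).
\]
Since $Q$ vanishes on $\cN$, for $b=-\varpi^{-2n}$ and $n\gg0$ we get
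\[
\xi(\varphi\cdot\psi(bQ))=\gamma_b\,T'(R^n\varphi)=\gamma_b\,\mu^n\,T'(\varphi).
\]
Therefore $\supp T'\subset\supp\xi$, as claimed.

\item Now take the slice $S$ at $e'$. By \ref{st:gauss}, the function $\xi|_S$ is non-zero in $L^{\alpha}(\Omega)$. By \eqref{eq:slice},
\[
\int_{\Omega}\big|\xi|_S\big|^{\alpha}=\Big(\sum_{n\ge0}q^{n((1+\alpha)\nu(e')-2d)}\Big)\int_{\Sigma}\big|\xi|_S\big|^{\alpha}.
\]
The series must converge, so $(1+\alpha)\nu(e)\le(1+\alpha)\nu(e')<2d$. This finishes the proof of Theorem \ref{thm:main}.

\item Let $f$ be as in Corollary \ref{cor:density}, and let $\Theta$ be a relative character with $\chi_1=\chi_2=1$. By Theorem \ref{thm:main}, $\Theta(f)$ is the absolutely convergent integral over $\Grs$ of $f$ times an $H\times H$-invariant function. Integrating first along the double cosets gives $\Theta(f)=0$. The corollary now follows from Lemma \ref{lem:sep}.
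\end{enumerate}

\smallskip
It remains to prove Theorem \ref{thm:nice}. The numbers $d$ and $\nu(e)$ do not change under field extensions, so we compute them over $\bar F$, which we identify with $\C$.

\begin{enumerate}[resume,label=Step \arabic*.,ref=Step \arabic*,leftmargin=*]
\item Suppose the pair is not nice. Then $m_{\beta}+m_{2\beta}\ge3$ for some indivisible root $\beta$. Take $g=\exp X$ for a small generic $X\in\ker\beta\subset\fa$. Then $V$ has rank one, $d=1+m_{\beta}+m_{2\beta}\ge4$, and the nilpotent cone is a hypersurface with finitely many orbits. For $e$ in an orbit of dimension $d-1$, the space $V^e$ is the line through $e$. So $\nu(e)=2d-4\ge d$. Thus $\alpha(\bbG(E),\bbH(E))\le1$ as soon as $X$ and $e$ are defined over $E$.

\item\label{st:BK} Suppose the pair is nice. By \ref{fact:ss}, each $\fp_s$ contains a Cartan subspace of $\fp$, so $(\fg_s,\fm)$ is nice too. Both $\nu$ and $d$ are additive in direct sums. We may therefore assume that $\fg$ is semisimple without proper non-zero $\theta$-stable ideals and that $\theta\ne1$, and we have to prove $\nu(e)<d=\dim\fp$ for nilpotent $e\in\fp$.

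The derived algebra of $Z_{\fh}(\fa)$ acts on each root space of $\fa$ preserving the non-degenerate symmetric form $B(X,\theta Y)$. These spaces have dimension at most $2$, so it acts trivially. It is then an ideal of $\fg$ inside $\fh$, hence zero. So the generic stabilizer $Z_{\fh}(\fa)$ of $\fh$ on $\fp$ is abelian. In this situation Benoist and Kobayashi \cite{BK15,BK21} proved that
\[
\Phi(x):=\sum_{\beta\text{ weight of }\fp}|\beta(x)|-\sum_{\beta\text{ weight of }\fh}|\beta(x)|\ \ge\ 0
\]
for all real cocharacters $x$ of a maximal torus of $\bbH$, the weights being counted with multiplicity. We take a torus whose Lie algebra contains $h_e$.

Let $\fg_j=\fh_j\oplus\fp_j$ be the eigenspaces of $\ad h_e$. For $j\ge0$, the eigenvalue $j$ has multiplicity $\dim\fp_j-\dim\fh_{j+2}$ on $\fp^e$. Thus
\[
2d-\nu(e)=\sum_{j\ge0}(j+2)(\dim\fp_j-\dim\fh_{j+2}).
\]
Subtracting $d=\dim\fp_0+2\sum_{j>0}\dim\fp_j$, we obtain
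\begin{equation}\label{eq:BK}
d-\nu(e)=\dim\fp_0+\dim\fh_1+\tfrac12\Phi(h_e)\ge0.
\end{equation}

\item\label{st:strict} Suppose that equality holds in \eqref{eq:BK}. Then $\fp_0=0$ and $\Phi(h_e)=0$. Also $\fg_1=0$, because $\dim\fp_1=\dim\fh_{-1}=\dim\fh_1$. For small $x$ we have
\[
0\le\Phi(h_e+x)+\Phi(h_e-x)=-2\sum_{\beta\text{ weight of }\fh_0}|\beta(x)|.
\]
So $\fg_0=\fh_0$ is a Cartan subalgebra of $\fg$, and $e$ is regular. As $\theta$ fixes $\fg_0$ and $\theta e=-e$, it acts on $\fg_{2k}$ by $(-1)^k$, and $\fg$ is simple.

The $\mathfrak{sl}_2$-summand of $\fg$ attached to an exponent $n$ contributes $\sum_{k=1}^n(-1)^{k-1}2k$ to $\frac12\Phi(h_e)$. This is $n+1$ for odd $n$ and $-n$ for even $n$. Even exponents occur only for $A_l$, for $D_l$ with $l$ odd, and for $E_6$. The total is $l+1$ for $A_l$ with $l$ odd, $(l-1)^2$ for $D_l$ with $l$ odd, and $16$ for $E_6$. Hence $\fg=\mathfrak{sl}_{2r+1}$ and $\fh=\mathfrak{s}(\mathfrak{gl}_{r+1}\oplus\mathfrak{gl}_r)$. This pair has a root with $m_{\beta}=2$ and $m_{2\beta}=1$, so it is not nice. This contradiction proves Theorem \ref{thm:nice}.
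\end{enumerate}

\section{Remarks}

\begin{remark}\label{rmk:earlier}
Rader and Rallis \cite{RR96} proved that relative characters are locally constant on $\Grs$, established their local expansions, and studied spaces of rank one. Local integrability was proved by Hakim \cite{Hak94} for Galois pairs, by Guo \cite{Guo98} for $\GL_{2n}(F)/\GL_n(E)$ with $E/F$ quadratic, and by Xue \cite{Xue22} for $\GL_{2n}(F)/(\GL_n(F)\times\GL_n(F))$. All these pairs are nice. We know of no earlier criterion that applies to a general $p$-adic symmetric pair.
\end{remark}

\begin{remark}
For $G=H\times H$, the number $\nu(e)$ is the dimension of the adjoint orbit of $e$. With $\alpha=1$, inequality \eqref{eq:key} is then the one that drives \cite{Tsa26}, and \ref{st:series} and \ref{st:sing} correspond to its two uses there. Exponents $\alpha>1$ for ordinary characters were obtained in \cite{GGH23} and \cite{Tsa26}. Tsai sums his series on Cartan subalgebras, using homogeneous Shalika germs and nilpotent orbital integrals. On a symmetric space a nilpotent orbit may carry no invariant measure, or a divergent one, and $R^*$ may have Jordan blocks. Working on slices avoids these difficulties.
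\end{remark}

\begin{remark}
Contracting slices were used for characters of real groups by Atiyah \cite{Ati88}. Invariant eigendistributions for real nice pairs were studied in \cite{Sek85,LS99}, and their integrability by Galina and Laurent \cite{GL04}, by means of differential equations. The inequality $\nu(e)<d$ for nice pairs is essentially due to Sekiguchi; \ref{st:BK} and \ref{st:strict} derive it without classifying orbits. The same quantity, together with the quadratic phase of \ref{st:gauss}, appears in the work on Gelfand pairs of Jacquet and Rallis \cite{JR96} and of Aizenbud and Gourevitch \cite{AG09}.
\end{remark}

\begin{remark}
Here are two examples. Let $W$ be a quadratic space of dimension $n\ge3$, and consider $\SO(W\oplus F)/\SO(W)$. Then $V$ is $0$ or $W$, and $\nu(e)=2n-4$ for $e\ne0$. So $\alpha(G,H)=2/(n-2)$ if $W$ is isotropic, and $\alpha(G,H)=\infty$ otherwise.

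For $\GL_n/\rO_n$, each $(\fg_s,\fm)$ is a form of a sum of pairs $(\mathfrak{gl}_k,\mathfrak{o}_k)$. An element with Jordan blocks of sizes $a_1\ge a_2\ge\cdots$ has $\nu(e)=\sum_{i<j}(a_i-1)a_j$. Over a large enough field one finds $\alpha(G,H)=\infty,9,8,6$ for $n=2,3,4,5$.
\end{remark}

\begin{remark}
Statement \ref{II} includes all irreducible $\pi$. When \ref{I} fails, the representation we produce has finite length, and we do not prove that it can be taken irreducible. We also make no claim about the converse of Corollary \ref{cor:density}.
\end{remark}

\section{Ingredients}\label{sec:ing}

We use the following standard facts on symmetric pairs; see \cite{KR71,Ric82,RR96,AG09}. Let $g\in\Gss$.

\begin{enumerate}[label=(\Alph*)]
\item\label{fact:ss} For every $x\in G$, the closure of $HxH$ contains an element $x'$ such that $s(x')$ is the semisimple part of $s(x)$. Over $\bar F$, the element $s(g)$ lies in a maximal $\theta$-split torus.
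\item The double coset $HgH$ is closed and carries an invariant measure $O_g$. The set $\Grs$ is open, with complement of measure zero. The group $M$ has finitely many orbits on $\cN$.
\item\label{fact:slice} Let $U=\{X\in\fp_s:\varrho(X)\le\eps_0\}$ with $\eps_0$ small. The map $(h_1,X,h_2)\mapsto h_1\exp(X)gh_2$ is a submersion $H\times U\times H\to G$. We have $s(\exp(X)g)=s\exp(2X)$, and the centralizer of its semisimple part is the centralizer in $\fg_s$ of the semisimple part of $X$.
\end{enumerate}

From now on we fix $g$ and a unitary character of $H\times H$. By \ref{fact:slice}, a distribution $\Theta$ transforming by this character restricts to a generalized function $\Theta_g(X)=\Theta(\exp(X)g)$ on $U$. We extend it by zero to $\fp_s$. It transforms under $M$ by a unitary character $\chi$. For $\varphi,\varphi'\in C_c^{\infty}(\fp_s)$ we write $\varphi\sim\varphi'$ if all $\chi$-equivariant distributions agree on them. Since taking coinvariants is right exact,
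\begin{equation}\label{eq:offN}
\text{if $J_{\chi}$ annihilates $\varphi$, then $\varphi\sim\varphi'$ for some $\varphi'\in C_c^{\infty}(\fp_s\setminus\cN)$.}
\end{equation}

Let $\bbM$ be the identity component of $\bbH\cap g\bbH g^{-1}$. Choose a lattice $\Lambda\subset\fp_s$ that is stable under a special parahoric group scheme of $\bbM$. Such a lattice is graded by the weights of a maximal split torus. By the Iwasawa decomposition, every cocharacter of $\bbM$ is conjugate, under the parabolic subgroup it defines, to one for which $\Lambda$ is graded.

The orthogonal complement of $\fp_s$ is $\fh+\Ad(g)\fh$. Write $\fg=\fh\oplus\fp_s\oplus\fc$ with $\fc\subset\Ad(g)\fh$. Let $|\cdot|$ be the norm on $\fg$, with values in $q^{\Z}\cup\{0\}$, whose unit ball is the sum of a lattice in $\fh$, the dual lattice of $\Lambda$ in $\fp_s$, and a lattice in $\fc$. Let $\|\cdot\|$ be the dual norm with respect to $B$; its unit ball in $\fp_s$ is $\Lambda$. For small $r\in q^{\Z}$, the set $K_r=\exp\{Z:|Z|\le r\}$ is a compact open subgroup of $G$. It is also parametrized by the chart
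\[
\kappa(Z_1+X+Z_2)=\exp(Z_1)\exp(X)\exp(Z_2),\qquad Z_1\in\fh,\ X\in\fp_s,\ Z_2\in\fc,
\]
on the same ball, with Jacobian of constant absolute value. By Taylor expansion there are $C_0$ and $r_0$ such that
\begin{equation}\label{eq:taylor}
|\kappa^{-1}(\exp(Z')\kappa(Z))-Z-Z'|\le C_0\,r\,|Z'|\qquad\text{for }|Z|,|Z'|\le r\le r_0.
\end{equation}

Suppose $\varphi\in C_c^{\infty}(\fp_s)$ is constant on $\|\cdot\|$-balls of radius $1/r$, with $r\le r_0$. Its inverse Fourier transform $\check\varphi$ is then supported in $\{|X|\le r\}$. Define a function $f_{\varphi,r}$ supported on $K_rg$ by
\[
f_{\varphi,r}(\kappa(Z_1+X+Z_2)g)=b_r\,\check\varphi(X).
\]
If $r_0$ is small and the constant $b_r>0$ is suitably chosen, then
\begin{equation}\label{eq:test}
\Theta(f_{\varphi,r})=\Theta_g(\check\varphi)\qquad\text{for all equivariant }\Theta.
\end{equation}

By a \emph{pure type of radius $\varrho_0$} we mean a character of some $K_r$ of the form $\exp Z\mapsto\psi(B(Z,Y))$, such that $\varrho=\varrho_0$ on the ball $\{Y'\in\fg:\|Y'-Y\|\le1/r\}$.

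\begin{lemma}\label{lem:radius}
All pure types that occur in the representations of one Bernstein component have the same radius.
\end{lemma}

\begin{proof}
Each irreducible representation in the component is a subquotient of $I_P^G(\sigma\otimes\omega)$, with $(P,\sigma)$ fixed and $\omega$ unramified. The restriction of this representation to a compact open subgroup does not depend on $\omega$, and it is irreducible for generic $\omega$ \cite[Ch.~VI]{Ren10}. So two types that occur in the component occur in a common irreducible representation, and some $x\in G$ intertwines them. If they are given by $(r_1,Y_1)$ and $(r_2,Y_2)$, then $\psi(B(Z,Y_1-\Ad(x)Y_2))=1$ whenever $|Z|\le r_1$ and $|\Ad(x)^{-1}Z|\le r_2$. By duality, the ball attached to the first type meets the $\Ad(x)$-image of the ball attached to the second. As $\varrho$ is $G$-invariant, the radii agree.
\end{proof}

\begin{lemma}\label{lem:packet}
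For every $\eps>0$ there are $A_{\eps},r_{\eps}>0$ with the following property. Let $r\le r_{\eps}$, and let $Y\in\fp_s$ satisfy $\varrho(Y)\ge\eps\|Y\|$ and $\|Y\|\ge A_{\eps}/r$. Let $\varphi$ be the indicator function of the $\|\cdot\|$-ball in $\fp_s$ with center $Y$ and radius $1/r$. Then $\varrho$ is constant on $\supp\varphi$, and $f_{\varphi,r}$ transforms under left translation by a pure type of radius $\varrho(Y)$.
\end{lemma}

\begin{proof}
The function $\varrho$ is continuous and homogeneous, and it is locally constant where it is non-zero. By compactness there is $A_{\eps}\in q^{\Z}$ such that $\varrho(Y')=\varrho(Y)$ for all $Y,Y'\in\fg$ with $\varrho(Y)\ge\eps\|Y\|$ and $\|Y'-Y\|\le\|Y\|/A_{\eps}$. Put $r_{\eps}=\min(r_0,1/(C_0A_{\eps}))$ and $r'=A_{\eps}/\|Y\|\le r$.

Since $Y$ is orthogonal to $\fh\oplus\fc$, the function $f_{\varphi,r}(\kappa(Z)g)$ is a constant multiple of $\psi(-B(Z,Y))$ on $\{|Z|\le r\}$. For $|Z'|\le r'$, the error term in \eqref{eq:taylor} pairs with $Y$ to an element of absolute value at most $C_0rA_{\eps}\le1$. So $K_{r'}$ acts on $f_{\varphi,r}$ by $\exp Z'\mapsto\psi(B(Z',Y))$, and this type is pure by the choice of $A_{\eps}$.
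\end{proof}

The next lemma and proposition follow the method of Howe \cite{How74} and Harish-Chandra \cite{HC99}, which Rader and Rallis \cite{RR96} extended to symmetric spaces. We give proofs in order to cover twists by characters and representations of finite length.

\begin{lemma}\label{lem:howe}
There are $\eps,A>0$ such that, for all $Y\in\fp_s$ with $\|Y\|\ge A$ and $\varrho(Y)\le\eps\|Y\|$, we have $1_{Y+\Lambda}\sim\varphi$ for a $\Lambda$-invariant function $\varphi$ supported in $\{Y':\|Y'\|<\|Y\|\}$.
\end{lemma}

\begin{proof}
By compactness it is enough to treat $Y=bY_0$, where $b\in F$ is large and $Y_0$ is close to a given $e\in\cN$ with $\|e\|=1$. Let $\fp_s^+$ be the sum of the positive weight spaces of $\lambda_e$. Then $e\in\fp_s^+\subset[\fm,e]$. By the choice of $\Lambda$, there is a cocharacter $\lambda$ with the same $\fp_s^+$ for which $\Lambda$ is graded. Put $\gamma=\Ad(\lambda(\varpi))$ and $L=\Lambda+\gamma^{-1}\Lambda$. Then $\|\gamma e\|<1$ and $L\subset\Lambda+\fp_s^+$.

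Each of the finitely many classes in $L/\Lambda$ thus has a representative $[Z,e]$ with $Z\in\fm$. For $b$ large and $Y_0$ close to $e$, the element $\exp(Z/b)$ lies in $\ker\chi$, preserves $\Lambda$, and maps $Y$ to
\[
Y+[Z,Y_0]+O(|b|^{-1})\in Y+[Z,e]+\Lambda.
\]
Hence $1_{Y+\Lambda}\sim[L:\Lambda]^{-1}1_{Y+L}$, which is equivalent to a multiple of $1_{\gamma Y+\gamma L}$. This function is $\Lambda$-invariant because $\gamma L\supset\Lambda$. It has the required support because $\|\gamma Y_0\|<1$ and $b$ is large.
\end{proof}

\begin{proposition}\label{prop:LCE}
If $\Theta$ is a relative character, then $\Theta_g=\hat T$ near $0$ for some $T\in J_{\chi}$.
\end{proposition}

\begin{proof}
Let $C_c(\fp_s/\Lambda)$ be the space of $\Lambda$-invariant test functions, and take $\eps$ from Lemma \ref{lem:howe}. Let $D$ be the space of restrictions to $C_c(\fp_s/\Lambda)$ of those $\chi$-equivariant distributions that vanish on $1_{Y+\Lambda}$ whenever $\varrho(Y)\ge\eps\|Y\|$ and $\|Y\|\ge A_{\eps}$. By Lemma \ref{lem:howe} and induction on $\|Y\|$, an element of $D$ is determined by its values on the $1_{Y+\Lambda}$ with $\|Y\|<\max(A,A_{\eps})$. So $D$ is finite-dimensional.

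Write $\Theta_g=\widehat{T_0}$ and $T_n=(R^*)^nT_0$. The representation $\pi$ lies in finitely many Bernstein components, so by Lemma \ref{lem:radius} it contains no pure type of large radius. Hence $\Theta$ vanishes on functions that transform by such a type. By \eqref{eq:test} and Lemma \ref{lem:packet} with $r=q^{-2n}$, the restriction of $T_n$ lies in $D$ for $n\gg0$. In the same way $T_n(\varphi')=0$ for each fixed $\varphi'\in C_c^{\infty}(\fp_s\setminus\cN)$ and $n\gg0$: write $\varphi'$ as a combination of indicator functions of small balls, and apply Lemma \ref{lem:packet} with a smaller $\eps$.

Let $I\subset C_c(\fp_s/\Lambda)$ be the subspace annihilated by $J_{\chi}$. Its image in $D^*$ is spanned by the images of finitely many functions. By \eqref{eq:offN}, $T_n$ vanishes on these for $n\gg0$, and hence on $I$. So $T_n$ agrees on $C_c(\fp_s/\Lambda)$ with an element of $J_{\chi}$. Then $T_0$ agrees on $C_c(\fp_s/\varpi^{-2n}\Lambda)$ with some $T\in J_{\chi}$, which means that $\Theta_g=\hat T$ on $\{|X|\le q^{-2n}\}$.
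\end{proof}

In the rest of this section all characters of $H$ are trivial. Let $\cC$ be the space of $H\times H$-coinvariants of $C_c^{\infty}(G)$. Its dual is the space of invariant distributions, and the relative characters form a subspace of this dual. The Bernstein center \cite{Ber84} acts on $C_c^{\infty}(G)$ through left translation, and it acts on $\cC$.

\begin{lemma}\label{lem:sep}
Relative characters separate the points of $\cC$.
\end{lemma}

\begin{proof}
Put $\cS=C_c^{\infty}(G/H)$. For each compact open subgroup $K$, the space $\cS^K$ is finitely generated over the Hecke algebra of $K$. This is the finite generation theorem of \cite{AAG12}. Its hypotheses are that $H$ has finitely many orbits on each flag variety of $G$, and that $\Hom_H(\tau,\C)$ is finite-dimensional for irreducible $\tau$. They hold by \cite{HW93} and \cite{Del10}.

So for each Bernstein component $\fs$ the summand $\cS_{\fs}$ is a finitely generated representation. By \cite{Ber84}, the center $\mathcal Z$ of $\fs$ is a finitely generated $\C$-algebra and each $\cS_{\fs}^K$ is a finite $\mathcal Z$-module. We have $\cC=\bigoplus_{\fs}\cC_{\fs}$ with
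\[
\cC_{\fs}=(\cS_{\fs})_H=(\cS_{\fs}\otimes\cS)_G=(\cS_{\fs}\otimes\cS_{\tilde\fs})_G,
\]
where $\tilde\fs$ is the contragredient component. If $\cS_{\tilde\fs}$ is generated by $k$ vectors fixed by $K$, then $\cC_{\fs}$ is a quotient of $(\cS_{\fs}^K)^k$. It is thus a finite $\mathcal Z$-module.

By Krull's intersection theorem, a non-zero $v\in\cC_{\fs}$ remains non-zero in $\cC_{\fs}/I\cC_{\fs}$ for some ideal $I\subset\mathcal Z$ of finite codimension. The representation $\pi=\cS_{\fs}/I\cS_{\fs}$ is finitely generated and admissible, and $\pi_H=\cC_{\fs}/I\cC_{\fs}$. Let $\ell_1$ be a linear form on $\pi_H$ with $\ell_1(v)\ne0$, and let $\ell_2$ be evaluation at the base point on $\tilde\pi\subset C^{\infty}(G/H)$. Then $\pi(f)\ell_2$ is the image of $f$ in $\pi$. The resulting relative character is non-zero on $v$ and vanishes on the other summands of $\cC$.
\end{proof}

\begin{proposition}\label{prop:real}
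There are $t>0$ and a relative character $\Theta$ whose local expansion $T\in J_1$ at $g$ satisfies
\[
T(R^n1_{\Lambda})=\vol\{Y\in\varpi^{-2n}\Lambda:\varrho(Y)\le t\}\qquad\text{for }n\gg0.
\]
\end{proposition}

\begin{proof}
Write $[\varphi]$ for the class of $f_{\varphi,r}$ in $\cC$, when this is defined. By \eqref{eq:test} it is independent of $r$, linear in $\varphi$, and unchanged if $\varphi$ is replaced by an equivalent function. The slice is transversal to $HgH$ at $g$, so $(O_g)_g$ is a positive multiple of $\delta_0$ near $0$. After shrinking $r_0$ and rescaling $O_g$, we have $O_g([\varphi])=\int\varphi$.

Let $P(x)=\sum_{i=0}^kp_ix^i$, with $p_k=1$, be the characteristic polynomial of $R^*$ on $J_1$. By \eqref{eq:offN}, $P(R)1_{\Lambda}\sim\varphi'$ for some $\varphi'\in C_c^{\infty}(\fp_s\setminus\cN)$. Write $\varphi'=\sum_ja_j\varphi_j$, where $\varphi_j$ is the indicator function of a small ball around a point $Y_j\in\supp\varphi'$. If the balls are small enough, there is $n_0$ such that for $n\ge n_0$ the class $[R^n1_{\Lambda}]$ is defined and Lemma \ref{lem:packet} applies to every $R^n\varphi_j$, giving the radius $q^{2n}\varrho(Y_j)$.

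For $t>0$, let $z$ be the idempotent of the Bernstein center that is $0$ on the components containing a pure type of radius greater than $t$, and $1$ on all others. By Lemmas \ref{lem:radius} and \ref{lem:packet}, for $n\ge n_0$,
\begin{equation}\label{eq:cut}
z[R^n\varphi_j]=
\begin{cases}
[R^n\varphi_j]&\text{if }q^{2n}\varrho(Y_j)\le t,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Put $v_n=z[R^n1_{\Lambda}]$ and $w_n=\int_{\varrho\le t}R^n1_{\Lambda}$. The set $\{\varrho\le t\}$ is $M$-invariant, and $\varrho$ is constant on the support of each $R^n\varphi_j$. So \eqref{eq:cut} gives
\begin{equation}\label{eq:rec}
\sum_ip_i\,O_g(v_{n+i})=O_g(z[R^n\varphi'])=\int_{\varrho\le t}R^n\varphi'=\sum_ip_i\,w_{n+i}\qquad(n\ge n_0).
\end{equation}

A test function has non-zero projection to only finitely many components. By Lemma \ref{lem:radius} we can therefore fix $t$ so large that, for $n_0\le n<n_0+k$, we have $v_n=[R^n1_{\Lambda}]$ and $\varrho\le t$ on $\varpi^{-2n}\Lambda$. Then $O_g(v_n)=w_n$ for these $n$, and by \eqref{eq:rec} for all $n\ge n_0$.

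By \eqref{eq:cut} we also have $\sum_ip_iv_{n+i}=0$ for $n\gg0$, so the $v_n$ span a finite-dimensional subspace of $\cC$. By Lemma \ref{lem:sep}, some relative character $\Theta'$, of a representation $\pi'$, agrees with $O_g$ on this subspace. Then $\Theta=\Theta'\circ z$ is a relative character of $z\pi'$, and $\Theta([R^n1_{\Lambda}])=w_n$ for $n\ge n_0$. By \eqref{eq:test} and Proposition \ref{prop:LCE}, the left side equals $T(R^n1_{\Lambda})$ for $n\gg0$.
\end{proof}

\begin{thebibliography}{GGH23}

\bibitem[AAG12]{AAG12} A.~Aizenbud, N.~Avni and D.~Gourevitch, \emph{Spherical pairs over close local fields}, Comment. Math. Helv. \textbf{87} (2012).

\bibitem[AG09]{AG09} A.~Aizenbud and D.~Gourevitch, \emph{Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet--Rallis's theorem}, Duke Math. J. \textbf{149} (2009).

\bibitem[Ati88]{Ati88} M.~Atiyah, \emph{Characters of semi-simple Lie groups}, Collected Works, vol.~4, Oxford Univ. Press, 1988.

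\bibitem[BK15]{BK15} Y.~Benoist and T.~Kobayashi, \emph{Tempered reductive homogeneous spaces}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem[BK21]{BK21} Y.~Benoist and T.~Kobayashi, \emph{Tempered homogeneous spaces III}, J. Lie Theory \textbf{31} (2021).

\bibitem[Ber84]{Ber84} J.~Bernstein, \emph{Le ``centre'' de Bernstein} (r\'edig\'e par P.~Deligne), Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[CCL26]{CCL26} L.~Cai, J.~Chai and Y.~Liu, \emph{Bessel distributions and Kloosterman sums}, arXiv:2606.29852.

\bibitem[Del10]{Del10} P.~Delorme, \emph{Constant term of smooth $H_{\psi}$-spherical functions on a reductive $p$-adic group}, Trans. Amer. Math. Soc. \textbf{362} (2010).

\bibitem[GL04]{GL04} E.~Galina and Y.~Laurent, \emph{$D$-modules and characters of semisimple Lie groups}, Duke Math. J. \textbf{123} (2004).

\bibitem[GGH23]{GGH23} I.~Glazer, J.~Gordon and Y.~Hendel, \emph{Integrability and singularities of Harish-Chandra characters}, preprint, 2023.

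\bibitem[Guo98]{Guo98} J.~Guo, \emph{Spherical characters on certain $p$-adic symmetric spaces}, preprint, Max-Planck-Institut f\"ur Mathematik, 1998.

\bibitem[Hak94]{Hak94} J.~Hakim, \emph{Admissible distributions on $p$-adic symmetric spaces}, J. Reine Angew. Math. \textbf{455} (1994).

\bibitem[HC99]{HC99} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, with notes by S.~DeBacker and P.~Sally, Univ. Lecture Ser. \textbf{16}, Amer. Math. Soc., 1999.

\bibitem[HW93]{HW93} A.~Helminck and S.~P.~Wang, \emph{On rationality properties of involutions of reductive groups}, Adv. Math. \textbf{99} (1993).

\bibitem[How74]{How74} R.~Howe, \emph{The Fourier transform and germs of characters (case of $\GL_n$ over a $p$-adic field)}, Math. Ann. \textbf{208} (1974).

\bibitem[JR96]{JR96} H.~Jacquet and S.~Rallis, \emph{Uniqueness of linear periods}, Compositio Math. \textbf{102} (1996).

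\bibitem[KR71]{KR71} B.~Kostant and S.~Rallis, \emph{Orbits and representations associated with symmetric spaces}, Amer. J. Math. \textbf{93} (1971).

\bibitem[LS99]{LS99} T.~Levasseur and J.~T.~Stafford, \emph{Invariant differential operators on the tangent space of some symmetric spaces}, Ann. Inst. Fourier \textbf{49} (1999).

\bibitem[RR96]{RR96} C.~Rader and S.~Rallis, \emph{Spherical characters on $p$-adic symmetric spaces}, Amer. J. Math. \textbf{118} (1996).

\bibitem[Ren10]{Ren10} D.~Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Cours Sp\'ecialis\'es \textbf{17}, Soc. Math. France, 2010.

\bibitem[Ric82]{Ric82} R.~W.~Richardson, \emph{Orbits, invariants, and representations associated to involutions of reductive groups}, Invent. Math. \textbf{66} (1982).

\bibitem[Sek85]{Sek85} J.~Sekiguchi, \emph{Invariant spherical hyperfunctions on the tangent space of a symmetric space}, Adv. Stud. Pure Math. \textbf{6} (1985).

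\bibitem[Tsa26]{Tsa26} C.-C.~Tsai, \emph{On local integrability results for $p$-adic reductive groups}, arXiv:2604.15079.

\bibitem[Wei64]{Wei64} A.~Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964).

\bibitem[Xue22]{Xue22} H.~Xue, \emph{Orbital integrals on $\GL_n\times\GL_n\backslash\GL_{2n}$}, Canad. J. Math. \textbf{74} (2022).

\end{thebibliography}

\end{document}
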